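# Mityagin's extension problem: analytic discs and a Wiener test

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1961 Mityagin asked for a geometric characterization of the compact sets $K\subset\mathbb R^n$ whose $C^\infty$ Whitney jets can be extended by a continuous linear operator. We give one in every dimension, in terms of small analytic discs attached to neighbourhoods of $K$. On the line we obtain an explicit Wiener-type test that involves only distances between points of $K$. A variant of this test characterizes the complemented closed ideals of $C^\infty(\mathbb R)$ with compact zero set. It follows that the smooth extension property on the line is stable under finite unions, which answers a question of Frerick, Jordá and Wengenroth.

## 1. Introduction

Let $K\subset\mathbb R^n$ be nonempty and compact, and let $\mathcal F(K)$ be the ideal of smooth functions that are flat on $K$. By Whitney's theorem [W1], the space of Whitney jets on $K$ is $\mathcal E(K)=C^\infty(\mathbb R^n)/\mathcal F(K)$. The set $K$ has the **extension property** if the quotient map has a continuous linear right inverse. An interval has this property and a point does not. Mityagin [M] asked for a geometric characterization; see [GU] for the history.

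Replacing $\mathcal F(K)$ by the ideal of all smooth functions vanishing on $K$ defines the **smooth extension property**.

### Previous results

- **Sufficient conditions.** Extension operators exist for half-spaces (Seeley [Se]), Lipschitz domains (Stein [S]), sets with polynomial cusps (Pawłucki–Pleśniak [PP]) and Markov sets (Pleśniak [Pl]). Białas-Cież and Pierzchała [BP] recently proved that the Markov sets are exactly those with a Hölder continuous Green function. The Markov property is not necessary (Goncharov [G]).
- **Functional criteria.** Tidten [T] proved that the extension property is equivalent to property (DN) of $\mathcal E(K)$. Frerick [F] gave equivalent inequalities for all jets, and for all polynomials.
- **Geometric criteria in special cases.** Frerick, Jordá and Wengenroth [FJW2] characterized extension without loss of derivatives. Goncharov and Ural [GU] settled a family of Cantor sets. They also showed that neither densities of Hausdorff contents nor the growth of Markov factors characterize the property.
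- **The smooth extension property on the line.** Fefferman–Ricci [FR] and Vogt [V] treated certain convergent sequences. The paper [FJW3] gives separate necessary conditions and sufficient conditions, and leaves open whether the property is stable under unions.

To our knowledge, no geometric characterization of either property was known for general compact sets, even when $n=1$.

### Results

Let $B(x,r)$ denote the open ball in $\mathbb C^n$, and put
$$K_\varepsilon=\{z\in\mathbb C^n:\operatorname{dist}(z,K)<\varepsilon\}.$$
An *analytic disc* is a map $f$ into $\mathbb C^n$ that is holomorphic near the closed unit disc. Its centre is $f(0)$. Proportions of its boundary are measured by arc length on the unit circle.

**Theorem 1.** *For a nonempty compact set $K\subset\mathbb R^n$ the following are equivalent.*

*(a) $K$ has the extension property.*

*(b) For every $b\in(0,1)$ there is $a\in(0,b)$ such that, for all small $\varepsilon$, every point of $K_{\varepsilon^b}$ is the centre of an analytic disc of diameter at most $\varepsilon^a$ with at least half of its boundary in $K_\varepsilon$.*

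*(c) For every $b\in(0,1)$ there is $a\in(0,b)$ such that the following holds for all small $\varepsilon$ and all $x\in K$. If $u\le1$ is plurisubharmonic on $B(x,\varepsilon^a)$ and $u\le0$ on $K_\varepsilon\cap B(x,\varepsilon^a)$, then $u\le\frac12$ on $B(x,\varepsilon^b)$.*

On the line the criterion becomes metric. For a nonempty compact $D\subset\mathbb R$, define its logarithmic capacity at resolution $\varepsilon$ by
$$c_\varepsilon(D)=\max_\mu\ \exp\iint\log\max(|t-t'|,\varepsilon)\,d\mu(t)\,d\mu(t'),$$
where $\mu$ runs over the probability measures on $D$. For $x\in K$ put
$$r_k=\varepsilon^{2^{-k}},\qquad w_k(x,\varepsilon)=\frac{\log r_k}{\log c_\varepsilon(K\cap[x-r_k,x+r_k])}.$$
The capacity here lies between $\varepsilon$ and $2r_k$. Hence $2^{-k}\le w_k\le2$ for fixed $k$ and small $\varepsilon$.

**Theorem 2.** *A nonempty compact set $K\subset\mathbb R$ has the extension property if and only if*
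$$\lim_{N\to\infty}\ \liminf_{\varepsilon\to0}\ \inf_{x\in K}\ \sum_{k=1}^Nw_k(x,\varepsilon)=\infty .$$

This is a special case of a result on ideals. For a closed ideal $I\subset C^\infty(\mathbb R)$, let $\nu(t)\in\{0,1,\dots,\infty\}$ be the least order of vanishing of its elements at $t$. Whitney's spectral theorem [W2] says that $I$ consists of all smooth functions vanishing to order at least $\nu(t)$ at every $t$. For a set $J$ write $\nu(J)=\sum_{t\in J}\nu(t)$.

**Theorem 3.** *Let $I\subset C^\infty(\mathbb R)$ be a closed ideal with nonempty compact zero set $K$, and put*
$$X^p_\varepsilon=\{x\in K:\nu((x-\varepsilon,x+\varepsilon))>p\}.$$
*Then $I$ is complemented if and only if, for some integer $p\ge0$,*
$$\lim_{N\to\infty}\ \liminf_{\varepsilon\to0}\ \inf_{x\in X^p_\varepsilon}\ \sum_{k=1}^Nw_k(x,\varepsilon)=\infty ,\tag{1}$$
*where $\inf\emptyset=\infty$.*

For $I=\mathcal F(K)$ we have $X_\varepsilon^p=K$, which gives Theorem 2. For the ideal of functions vanishing on $K$, the set $X^p_\varepsilon$ consists of those $x\in K$ for which $(x-\varepsilon,x+\varepsilon)$ contains more than $p$ points of $K$. So Theorem 3 also characterizes the smooth extension property on the line. We do not treat that property for $n\ge2$.

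**Corollary 4.** *For compact subsets of $\mathbb R$:*

*(i) the smooth extension property is stable under finite unions;*

*(ii) both extension properties are invariant under bi-Hölder bijections.*

In the plane no criterion can have such invariance.

**Proposition 5.** *For every integer $k\ge1$, some $C^k$ diffeomorphism of $\mathbb R^2$ maps a compact set with the extension property onto one without it.*

### Method

The construction follows the idea of Street's extension theorem [St], where reflection across the boundary is unavailable. Street reproduces a function by kernels that are supported inside the domain and have vanishing moments of all positive orders, and then extends one scale at a time. His basic kernel comes from an uncertainty principle, by an argument of Nazarov. One-sided kernels go back to [Se], [S] and Rychkov [Ry].

An arbitrary compact set contains no cone or flow line that could carry such a kernel. We instead derive from (c) an uncertainty principle involving many scales at once, and obtain the kernels by duality. Under a local Markov inequality, measures on $K$ were used for extension in [FJW1, FJW2].

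For necessity we combine the interpolation inequality behind (DN) with $L^2$ extension from a point. This way of passing from plurisubharmonic to holomorphic functions follows Demailly [D], and is also used in [BP]. On the line we use polynomials with zeros on $K$, as [GU] did for Cantor sets.

## 2. Preliminaries

Functions are complex valued. Put $\|G\|_k=\max_{|\alpha|\le k}\sup_{\mathbb R^n}|\partial^\alpha G|$, and let $C_b^\infty$ be the space on which all these norms are finite. Constants $C$ never depend on $\varepsilon$, on the points considered, or on $G$. Smallness of $\varepsilon$ is always uniform in $x$.

A *cutoff for a compact set $D$ at scale $\rho\le1$* is a smooth function that equals $1$ within distance $\rho/2$ of $D$, is supported within distance $\rho$ of $D$, and has $k$-th norm at most $C_k\rho^{-k}$. For empty $D$ it is $0$.

Fix a Schwartz function $\psi$ with $\hat\psi\in C_c^\infty(\{|\xi|<1\})$ and $\hat\psi=1$ for $|\xi|\le\frac12$. Put $\psi_\delta=\delta^{-n}\psi(\cdot/\delta)$. The moments of $\psi$ of positive order vanish, so
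$$\|G-\psi_\delta*G\|_k\le C_{k,m}\,\delta^m\|G\|_{k+m}.\tag{2}$$

We use two theorems from several complex variables.

**Poletsky's theorem [Po].** If $\varphi$ is upper semicontinuous on a ball $B\subset\mathbb C^n$ and $z\in B$, then
$$\sup\{u(z):u\text{ plurisubharmonic on }B,\ u\le\varphi\}=\inf_f\frac1{2\pi}\int_0^{2\pi}\varphi(f(e^{i\theta}))\,d\theta,$$
where $f$ runs over the analytic discs in $B$ with centre $z$.

**The Ohsawa–Takegoshi theorem [OT].** Let $\varphi$ be plurisubharmonic on a ball $B\subset\mathbb C^n$ of radius $\delta$, and let $\varphi(z_0)>-\infty$. Then there is a holomorphic $F$ on $B$ with $F(z_0)=e^{\varphi(z_0)}$ and $\int_B|F|^2e^{-2\varphi}\le C_n\delta^{2n}$.

### Splittings

Let $I\supset\mathcal F(K)$ be a closed ideal. A *splitting* for $I$ is a continuous linear map $S:C_b^\infty\to C_b^\infty$ that vanishes on $I\cap C_b^\infty$ and satisfies $SG-G\in I$ for all $G$.

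A splitting exists if and only if $I$ is complemented. To see this, let $\chi$ be a cutoff for $K$. If $\Pi$ is a continuous projection with kernel $I$, then $\chi\Pi$ is a splitting. If $S$ is a splitting, then $G\mapsto S(\chi G)$ is such a projection.

Given a splitting, choose integers $\sigma(l)\ge1$ with $\|SG\|_l\le C_l\|G\|_{\sigma(l)}$, and put $s=\sigma(0)$. If $G-G'\in I$, then $SG=SG'$. The Landau–Kolmogorov inequality therefore gives
$$\|SG\|_q\le C\,\|G'\|_s^{1-q/l}\,\|G\|_{\sigma(l)}^{q/l}\qquad(1\le q\le l,\ G-G'\in I).\tag{3}$$

### The extremal quantity

Let $x\in K$ and $0<a<b<1$. Call a plurisubharmonic function $u$ on $B(x,\varepsilon^a)$ *admissible* if $u\le1$, and $u\le0$ on $K_\varepsilon\cap B(x,\varepsilon^a)$. We allow $u\equiv-\infty$. Put
$$\omega(x,\varepsilon;a,b)=\sup\{u(z):u\text{ admissible},\ z\in B(x,\varepsilon^b)\}\in[0,1].$$
Restricting and renormalizing an admissible function shows that
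$$\omega(x,\varepsilon;a,c)\le\omega(x,\varepsilon;a,b)\,\omega(x,\varepsilon;b,c)\qquad(a<b<c).\tag{4}$$

For a family $X=(X_\varepsilon)_{0<\varepsilon<1}$ of subsets of $K$, consider the following condition.

> $(\mathrm P_X)$ For every $b\in(0,1)$ there is $a\in(0,b)$ such that $\omega(x,\varepsilon;a,b)\le\frac12$ for all small $\varepsilon$ and all $x\in X_\varepsilon$.

By (4), the number $\frac12$ may be replaced by any number in $(0,1)$. Condition (c) of Theorem 1 is the case $X_\varepsilon=K$.

## 3. Reproducing kernels supported on $K$

**Proposition 6.** *Assume $(\mathrm P_X)$. There are constants $C_m$ and integers $\lambda(m)$ with the following property. For $0<\varepsilon<1$, $x\in X_\varepsilon$ and $y\in\mathbb R^n$ with $|y-x|\le\varepsilon$, there is a complex measure $\mu$ on $K$ such that*
$$\Big|G(y)-\int G\,d\mu\Big|\le C_m\,\varepsilon^m\|G\|_{\lambda(m)}\qquad\text{for all }m\ge0,\ G\in C_b^\infty.\tag{5}$$

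One measure works for all $m$. In particular, its moments of positive order about $y$ vanish up to an error $O(\varepsilon^m)$, for every $m$.

*Proof.* Write $\tau=\varepsilon^{1/4}$. By $(\mathrm P_X)$ we can choose exponents $a_1=\frac12$, $0<a_{m+1}<a_m/2$, and thresholds $1>\varepsilon_1>\varepsilon_2>\dots\to0$, such that
$$\tau\le\tfrac1{25},\qquad3\varepsilon^{a_m}\le\varepsilon^{a_m/2},\qquad\omega(x,\varepsilon;a_{m+1},a_m/2)\le\tfrac14\tag{6}$$
whenever $\varepsilon\le\varepsilon_m$ and $x\in X_\varepsilon$.

If $\varepsilon>\varepsilon_1$, take $\mu=0$. Otherwise let $M$ be the largest index with $\varepsilon\le\varepsilon_M$. Put
$$\delta_m=\varepsilon^{a_m},\qquad\mathcal T_m=\{z\in\mathbb C^n:|\operatorname{Im}z|<3\delta_m\}.$$
These tubes increase with $m$.

Let $\mathcal N(G)$ be the infimum of all $t>0$ for which there is a decomposition $G=F_0+\dots+F_M$ on $\mathbb R^n$ such that

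- $|F_0|\le t$ on $\mathbb R^n$;
- for $m\ge1$, $F_m$ is holomorphic on $\mathcal T_m$ and $|F_m|\le t\tau^{-m}$ there.

This is a seminorm on $C_b^\infty$, and $\mathcal N(G)\le\|G\|_0$.

**Step 1: an uncertainty principle.** We claim that
$$|G(y)|\le3\tau^{-2}\max\Big(\sup_K|G|,\ \mathcal N(G)\Big).\tag{7}$$
By homogeneity we may assume that $|G|\le1$ on $K$ and that $G$ has a decomposition with $t=1$. Put $H_m=F_m+\dots+F_M$. We prove by downward induction that
$$|H_m|\le2\tau^{-m-1}\quad\text{on }B(x,3\delta_m),\qquad1\le m\le M.\tag{8}$$

This is clear for $m=M$. Assume it for $m+1$. On $K$ we have
$$|H_{m+1}|\le1+\sum_{l=0}^m\tau^{-l}\le3\tau^{-m}.$$
A point of $K_\varepsilon\cap B(x,\delta_{m+1})$ is joined to $K$ by a segment of length less than $\varepsilon$ inside $B(x,2\delta_{m+1})$. By Cauchy's estimate, $H_{m+1}$ changes along this segment by at most
$$2\tau^{-m-2}\varepsilon/\delta_{m+1}\le2\tau^{-m}.$$
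Thus $|H_{m+1}|\le5\tau^{-m}$ on $K_\varepsilon\cap B(x,\delta_{m+1})$. Consequently
$$u=\frac{\log(\tau^m|H_{m+1}|/5)}{\log\tau^{-2}}$$
is admissible on $B(x,\delta_{m+1})$. By (6), $u\le\frac14$ on $B(x,3\delta_m)$. On that ball we therefore have
$$|H_{m+1}|\le5\tau^{-m-1/2}\le\tau^{-m-1}.$$
Adding $F_m$ proves (8). Finally $|G(y)|\le1+|H_1(y)|\le3\tau^{-2}$, which is (7).

**Step 2: duality.** By (7) and the Hahn–Banach theorem, the functional $(G|_K,G)\mapsto G(y)$ extends to a linear functional $\Phi$ on $C(K)\times C_b^\infty$ with
$$|\Phi(f,G)|\le3\tau^{-2}\max\Big(\sup_K|f|,\ \mathcal N(G)\Big).$$
Let $\mu$ represent $f\mapsto\Phi(f,0)$. Then
$$\Big|G(y)-\int G\,d\mu\Big|=|\Phi(0,G)|\le3\tau^{-2}\mathcal N(G).\tag{9}$$

**Step 3: estimating the seminorm.** We show that, for $m\ge1$ and $h=\lceil m/(4a_m)\rceil$,
$$\mathcal N(G)\le C_m\tau^m\|G\|_h.\tag{10}$$
If $m>M$, then $\varepsilon>\varepsilon_m$, and (10) follows from $\mathcal N(G)\le\|G\|_0$.

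If $m\le M$, put $G_l=\psi_{\delta_l}*G$ and take
$$F_0=G-G_1,\qquad F_l=G_l-G_{l+1}\quad(1\le l<m),\qquad F_m=G_m,$$
with the remaining terms zero. For $l\ge1$ we have $F_l=\psi_{\delta_l/2}*F_l$. The function $\psi$ is entire, and $\int|\psi(t+iv)|\,dt$ is bounded for $|v|\le6$. Hence $F_l$ is entire and $\sup_{\mathcal T_l}|F_l|\le C\|F_l\|_0$.

By (2), for $l<m$ we have $\|F_l\|_0\le C\delta_m^h\|G\|_h\le C\tau^m\|G\|_h$. Also $\|F_m\|_0\le C\|G\|_0$. This proves (10).

Now (9), together with (10) for the index $4m+2$, gives (5). ∎

## 4. Summing over scales

**Proposition 7.** *Let $d:\mathbb R^n\to[0,\infty)$ be $1$-Lipschitz with $d\ge\operatorname{dist}(\cdot,K)$. Suppose that, whenever $0<\rho\le1$ and $d(y)\le\rho$, there is a measure $\mu_{\rho,y}$ on $K$ satisfying (5) with $\rho$ in place of $\varepsilon$.*

*Then there is a continuous linear map $S_0:C_b^\infty\to C_b^\infty$ such that $S_0G$ depends only on $G|_K$. Moreover, for all $\alpha$ and $m\ge1$ there are $C$ and $h$ with*
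$$|\partial^\alpha(S_0G-G)(y)|\le C\,d(y)^m\|G\|_h\qquad(y\in\mathbb R^n).\tag{11}$$

*Proof.* For $j\ge0$ put $\rho_j=2^{-j}$. Let $\chi_j$ be a cutoff for $\{d\le\rho_j/2\}$ at scale $\rho_j/2$. It is supported in the compact set $\{d\le\rho_j\}$.

Partition this set into finitely many Borel pieces of diameter at most $e^{-1/\rho_j}$, and choose a point $y_i$ in each. Let $V_jG$ equal $\int G\,d\mu_{\rho_j,y_i}$ on the $i$-th piece and $0$ elsewhere. For every $m$,
$$|\chi_j(V_jG-G)|\le C_m\rho_j^m\|G\|_{\lambda(m)+1}.$$

Put $T_jG=\psi_{\rho_j^2}*(\chi_jV_jG)$. This depends only on $G|_K$. The last estimate, together with (2) applied to $\chi_jG$, gives
$$\|T_jG-\chi_jG\|_k\le C_{k,m}\big(\rho_j^{m-2k}\|G\|_{\lambda(m)+1}+\rho_j^{m-k}\|G\|_{k+m}\big).\tag{12}$$

The function $\theta_j=\chi_{j+1}-\chi_{j+2}$ is supported in $\{\rho_j/8\le d\le\rho_j/2\}$, where $\chi_j=1$. Define
$$S_0G=\chi_1G+\sum_{j\ge0}\theta_j\,(T_jG-\chi_jG).$$
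Since $m$ in (12) is arbitrary, the series converges in $C_b^\infty$ and $S_0$ is continuous. Estimate (11) follows from (12), the support of $\theta_j$, and the fact that $\chi_1=1$ on $\{d\le\frac14\}$.

On $\{d>0\}$ we have $\sum_j\theta_j=\chi_1$, so $S_0G=\sum_j\theta_jT_jG$ there. On $\{d=0\}\subset K$ we have $S_0G=G$. Thus $S_0G$ depends only on $G|_K$. ∎

## 5. Proof of Theorem 1

**(c) ⇒ (a).** By Proposition 6, Proposition 7 applies with $d=\operatorname{dist}(\cdot,K)$. (For $\rho=1$ take the zero measure.) By (11), $S_0$ is a splitting for $\mathcal F(K)$.

**(a) ⇒ (c).** Let $S$ be a splitting for $\mathcal F(K)$, with $s$ and $\sigma$ as in (3). Given $b$, choose in this order
$$A=2(n+s+2),\qquad q=\lceil2A/b\rceil,\qquad l=q(A+1),\qquad a=\min(b/2,\,1/\sigma(l)).$$
Put $\delta=\varepsilon^a$. Suppose that $u$ is admissible on $B(x,\delta)$ and that $u(z_0)>\frac12$ for some $z_0\in B(x,\varepsilon^b)$. We show that this is impossible for small $\varepsilon$.

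Apply the Ohsawa–Takegoshi theorem with $\varphi=A\log(1/\varepsilon)\,u$. It gives a holomorphic $F$ with $|F(z_0)|\ge\varepsilon^{-A/2}$ and
$$\int_{B(x,\delta)}|F|^2\le C\delta^{2n}\varepsilon^{-2A},\qquad\int_{K_\varepsilon\cap B(x,\delta)}|F|^2\le C.$$
By the mean value inequality,
$$|F|\le C\varepsilon^{-A}\ \text{ on }B(x,\tfrac34\delta),\qquad|F|\le C\varepsilon^{-n}\ \text{ on }K_{\varepsilon/2}\cap B(x,\tfrac34\delta).$$

Let $\chi$ be a cutoff for $\{x\}$ at scale $\delta/2$, and $\kappa$ a cutoff for $K$ at scale $\varepsilon/4$. On $\mathbb R^n$ put $G=\chi F$ and $G'=\kappa G$. Then $G-G'\in\mathcal F(K)$. Cauchy's estimates give
$$\|G'\|_s\le C\varepsilon^{-n-s},\qquad\|G\|_{\sigma(l)}\le C\varepsilon^{-A}\delta^{-\sigma(l)}\le C\varepsilon^{-A-1}.$$
By (3), $\|SG\|_q\le C\varepsilon^{-n-s-1}$.

The functions $SG$ and $F$ have the same Taylor series at $x$. Expand $F$ at $x$ to order $q$, and bound the remainder by Cauchy's estimates. Since $(b-a)q\ge A$, we obtain
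$$\varepsilon^{-n-s-2}\le|F(z_0)|\le C\varepsilon^{-n-s-1}+C\varepsilon^{-A}(\varepsilon^b/\delta)^q\le C\varepsilon^{-n-s-1}.$$
This fails for small $\varepsilon$.

**(b) ⇒ (c).** Given $b$, take $a$ from (b). Let $x\in K$ and $z\in B(x,\varepsilon^b)$. For small $\varepsilon$, the disc $f$ with centre $z$ given by (b) lies in $B(x,\varepsilon^{a/2})$. If $u$ is admissible on this ball, the mean value inequality for $u\circ f$ gives $u(z)\le\frac12$.

**(c) ⇒ (b).** Given $b$, choose $a$ such that $\omega(x,\varepsilon;a,b)\le\frac14$ for all small $\varepsilon$ and all $x\in K$. Let $z\in B(x,\varepsilon^b)$ with $x\in K$.

The indicator function of $B(x,\varepsilon^a)\setminus K_\varepsilon$ is upper semicontinuous on $B(x,\varepsilon^a)$. Its plurisubharmonic minorants are exactly the admissible functions. Poletsky's theorem gives a disc in this ball with centre $z$ and more than half of its boundary in $K_\varepsilon$. Its diameter is at most $2\varepsilon^a\le\varepsilon^{a/2}$. ∎

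## 6. Proof of Theorem 3

Now $n=1$. We use the standard bound for divided differences with possibly repeated nodes in an interval $J$:
$$|G[x_0,\dots,x_q]|\le\frac1{q!}\sup_J|G^{(q)}|.\tag{13}$$

### Sufficiency

**Lemma 8.** *Condition (1) implies $(\mathrm P_X)$ for $X_\varepsilon=X^p_\varepsilon$.*

*Proof.* Given $b$, fix $k_0$ with $2^{-k_0}\le b$, and let $N\ge k_0$. Let $u$ be admissible on $B(x,r_{N+2})$. Replacing $u$ by $\max(u,0)$, we may assume $u\ge0$. Put $M_k=\max_{|z-x|\le r_k}u(z)$. We claim that, for small $\varepsilon$,
$$M_k\le(1-w_k/3)\,M_{k+1}\qquad(k_0\le k\le N).\tag{14}$$

Let $D=K\cap[x-r_k,x+r_k]$ and $E=\{z\in\mathbb C:\operatorname{dist}(z,D)\le\varepsilon/2\}$. The ordinary logarithmic capacity of $E$ satisfies
$$\tfrac12c_\varepsilon(D)\le\operatorname{cap}E\le2r_k.\tag{15}$$
The upper bound holds because $E\subset B(x,2r_k)$. For the lower bound, convolve a maximizing measure for $c_\varepsilon(D)$ with the uniform probability measure $\eta$ on the circle $|\zeta|=\varepsilon/2$, and use
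$$\iint\log|z+\zeta-\zeta'|\,d\eta(\zeta)\,d\eta(\zeta')=\int\log\max(|z-\zeta'|,\tfrac\varepsilon2)\,d\eta(\zeta')\ge\log\max(|z|,\tfrac\varepsilon2).$$

Let $\mu_E$ be the equilibrium measure of $E$, and put
$$g(z)=\int\log|z-t|\,d\mu_E(t)-\log\operatorname{cap}E.$$
This function is harmonic off $E$, and it is nonnegative by Frostman's theorem [Ra]. For $|z-x|\le r_k$ we have $g(z)\le\log(3r_k/\operatorname{cap}E)$. For $|z-x|=r_{k+1}$ and small $\varepsilon$,
$$g(z)\ge\gamma:=\log\frac{r_{k+1}}{2\operatorname{cap}E}>0.$$

Since $u=0$ near $E$, the maximum principle on $B(x,r_{k+1})\setminus E$ gives $u\le M_{k+1}g/\gamma$. Therefore
$$M_k\le M_{k+1}\Big(1-\frac1\gamma\log\frac{r_{k+1}}{6r_k}\Big).$$
By (15), $\gamma\le\log(1/c_\varepsilon(D))$. Since $r_{k+1}=r_k^{1/2}$, we also have $\log(r_{k+1}/(6r_k))\ge\frac13\log(1/r_k)$ for small $\varepsilon$. This proves (14).

Multiply the inequalities (14), and use $w_k\le2$ for $k<k_0$. We obtain
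$$\omega(x,\varepsilon;2^{-N-2},b)\le\exp\Big(\frac{2k_0}3-\frac13\sum_{k=1}^Nw_k(x,\varepsilon)\Big).$$
By (1), for a suitable $N$ the right side is at most $\frac12$ for all small $\varepsilon$ and all $x\in X^p_\varepsilon$. ∎

Assume (1). If $\nu(\mathbb R)\le p$, then $I$ has finite codimension and is complemented. Otherwise define
$$d(y)=\inf\{r>0:\nu((y-r,y+r))>p\}.$$
This function is finite and $1$-Lipschitz, and $d\ge\operatorname{dist}(\cdot,K)$.

If $d(y)\le\rho<\frac14$, then $(y-2\rho,y+2\rho)$ contains a point of $X^p_{4\rho}$. Lemma 8 and Proposition 6, with $\varepsilon=4\rho$, supply the measure $\mu_{\rho,y}$. For $\rho\ge\frac14$ take the zero measure. Let $S_0$ be the operator of Proposition 7, and put $R=G-S_0G$.

It remains to correct $S_0G$ on $U=\{d>0\}$. Take a Whitney cover of $U$ by closed intervals $J$ of bounded overlap, locally finite in $U$, with
$$|J|<\min(d,1)\le C|J|\quad\text{on }J.$$
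For example, take the concentric doubles of the maximal dyadic intervals $Q$ with $4|Q|\le\inf_Q\min(d,1)$. Let $(\phi_J)$ be a subordinate partition of unity with $\|\phi_J\|_k\le C_k|J|^{-k}$.

Since $|J|<d$ on $J$, we have $\nu(J)\le p$. Let $L_JR$ be the Hermite polynomial of degree less than $\nu(J)$ for which $R-L_JR$ vanishes to order at least $\nu(t)$ at each $t\in J$. It is zero if $J$ misses $K$. If $J$ meets $K$, then $d$ is uniformly bounded on $J$, so $d\le C|J|$ there.

Newton's formula, (13) and (11) now show that for every $k$ there is $h$ with
$$\|\phi_JL_JR\|_k\le C|J|\,\|G\|_h.$$
The intervals that meet $K$ have finite total length. Hence
$$SG=S_0G+\sum_J\phi_JL_JR$$
converges in $C_b^\infty$ and defines a continuous linear map.

The function $G-SG$ is flat on $\{d=0\}$, because $R$ and every term of the series are flat there. On $U$ it equals $\sum_J\phi_J(R-L_JR)$, which vanishes to order at least $\nu(t)$ at each $t$. So $G-SG\in I$. If $G\in I$, then $S_0G=0$ and every $L_JG=0$, so $SG=0$. Thus $S$ is a splitting.

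### Necessity

We need a version of Fekete's argument at resolution $\varepsilon$.

**Lemma 9.** *For a nonempty compact $D\subset\mathbb R$ and an integer $N\ge0$, there are $y_1,\dots,y_N\in D$, not necessarily distinct, with*
$$\prod_{i=1}^N\max(|t-y_i|,\varepsilon)\le\varepsilon^{-1}c_\varepsilon(D)^{N+1}\qquad(t\in D).$$

*Proof.* Choose $y_0,\dots,y_N\in D$ maximizing $\prod_{i<j}\max(|y_i-y_j|,\varepsilon)$. Put $\pi_i=\prod_{j\ne i}\max(|y_i-y_j|,\varepsilon)$. Testing $c_\varepsilon(D)$ with equal masses at these points gives
$$\prod_{i=0}^N(\varepsilon\pi_i)\le c_\varepsilon(D)^{(N+1)^2}.$$
After relabelling, $\varepsilon\pi_0\le c_\varepsilon(D)^{N+1}$. By maximality, replacing $y_0$ by $t$ cannot increase $\pi_0$. ∎

Let $S$ be a splitting for $I$, with $s$ and $\sigma$ as in (3). Put $q=s+1$ and $A=2(s+2)$. We prove (1) with $p=q$. By adding consecutive blocks of indices, it suffices to prove the following.

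**Claim.** *For every $k_0\ge0$ there is $k_1>k_0$ such that $\sum_{k_0<k\le k_1}w_k(x,\varepsilon)>\frac14$ for all small $\varepsilon$ and all $x\in X^q_\varepsilon$.*

Put $l=2^{k_0+2}(s+3)q$, and choose $k_1>k_0$ with $2^{k_1}\ge\sigma(l)$. Suppose that the sum is at most $\frac14$ for some $x\in X^q_\varepsilon$. We show that $\varepsilon$ cannot be small. Write $r=r_{k_0}\ge\varepsilon$.

**A polynomial that is small on $K$ away from $x$.** For $k_0<k\le k_1$ put
$$D_k=\{t\in K:r_{k-1}\le|t-x|\le r_k\},\qquad N_k=\lfloor A2^kw_k\rfloor,$$
and let $D=\bigcup_kD_k$. If $D_k$ is nonempty, the definition of $w_k$ gives $c_\varepsilon(D_k)\le\varepsilon^{1/(2^kw_k)}$. Lemma 9 then gives $N_k$ points $y_{k,i}\in D_k$ with
$$\prod_i\max(|t-y_{k,i}|,\varepsilon)\le\varepsilon^{A-1}\qquad(t\in D_k).\tag{16}$$

Omitting the empty $D_k$, define
$$P(z)=\prod_{k,i}\frac{z-y_{k,i}}{x-y_{k,i}}.$$
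Then $P(x)=1$, and the degree of $P$ is bounded independently of $\varepsilon$ and $x$. The product of the denominators has modulus at least
$$\prod_kr_{k-1}^{N_k}\ge\varepsilon^{2A\sum_kw_k}\ge\varepsilon^{A/2}.$$
For small $\varepsilon$ and complex $z$ this gives three bounds.

1. If $|z-x|\le\frac12$, then $|P(z)|\le\varepsilon^{-A/2}$, since every numerator has modulus at most $1$.
2. If $\operatorname{dist}(z,D)\le2\varepsilon$, then $|P(z)|\le C\varepsilon^{A/2-1}=C\varepsilon^{s+1}$. This follows from (16), since $|z-y|\le3\max(|t-y|,\varepsilon)$ when $|z-t|\le2\varepsilon$.
3. If $|z-x|\le4r$, then $|P(z)|\le C$, since every factor has modulus at most $5$.

**The test function.** Because $x\in X^q_\varepsilon$, there are nodes $x_0=x,x_1,\dots,x_q$ in $(x-\varepsilon,x+\varepsilon)$ among which each point $t$ occurs at most $\nu(t)$ times. Put
$$Q(z)=\prod_{j=1}^q(z-x_j),\qquad H=PQ.$$
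The polynomial $H-Q$ is divisible by $\prod_{j=0}^q(z-x_j)$. Hence $H[x_0,\dots,x_q]=1$.

Let $\chi$ and $\chi'$ be cutoffs for $\{x\}$ at scales $r_{k_1}$ and $2r$, and let $\kappa$ be a cutoff for $D$ at scale $\varepsilon$. Define
$$G=\chi H,\qquad G'=\chi'G+\kappa(1-\chi')G.$$
Then $G-G'=(1-\chi')(1-\kappa)\chi H$. At every point of $K$ one of the first three factors is flat, so $G-G'\in I$. The three bounds above and Cauchy's estimates give
$$\|G'\|_s\le Cr^{q-s}+C\varepsilon\le Cr,\qquad\|G\|_{\sigma(l)}\le C\varepsilon^{-A/2}r_{k_1}^{-\sigma(l)}\le C\varepsilon^{-s-3}.$$

Near the nodes $G=H$, and $SG-G\in I$. So $(SG)[x_0,\dots,x_q]=1$. By (13), (3) and the choice of $l$,
$$1\le\|SG\|_q\le Cr^{1-q/l}\varepsilon^{-(s+3)q/l}\le Cr^{1/2}r^{-1/4}=Cr^{1/4}.$$
This fails for small $\varepsilon$. The Claim follows, and with it Theorems 3 and 2. ∎

## 7. Consequences

**Proof of Corollary 4.** (i) Let $K'$ and $K''$ satisfy (1) for their vanishing ideals, with integers $p'$ and $p''$. Put $K=K'\cup K''$ and $p=p'+p''$.

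Let $x\in X^p_\varepsilon(K)$. Then one of the two sets, say $K'$, has more than $p'$ points in $(x-\varepsilon,x+\varepsilon)$. Any such point $x'$ belongs to $X^{p'}_{2\varepsilon}(K')$.

For fixed $k$ and small $\varepsilon$, the interval of radius $(2\varepsilon)^{2^{-k}}$ about $x'$ lies in $[x-r_{k+1},x+r_{k+1}]$. Since $c_{2\varepsilon}\le2c_\varepsilon$, it follows that
$$w^K_{k+1}(x,\varepsilon)\ge\tfrac14\,w^{K'}_k(x',2\varepsilon).$$
So $K$ satisfies (1).

(ii) Let $h:K\to K'$ be a bi-Hölder bijection. There is $\Lambda=2^j$ such that
$$|t-t'|^\Lambda\le|h(t)-h(t')|\le|t-t'|^{1/\Lambda}$$
whenever either distance is small. Put $\varepsilon'=\varepsilon^\Lambda$. For small $\varepsilon$, if $h(x)\in X^p_{\varepsilon'}(K')$, then $x\in X^p_\varepsilon(K)$. This holds for both kinds of ideal.

The image of $D=K\cap[x-r_k,x+r_k]$ lies within distance $r_k^{1/\Lambda}=(\varepsilon')^{2^{-k-2j}}$ of $h(x)$. Also $c_{\varepsilon'}(h(D))\ge c_\varepsilon(D)^\Lambda$. Hence
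$$w^{K'}_{k+2j}(h(x),\varepsilon')\ge\Lambda^{-2}w^K_k(x,\varepsilon),$$
and (1) passes from $K$ to $K'$. ∎

**Proof of Proposition 5.** Put $\vartheta=8^{-k-1}$ and $\beta=1/(k+1)$. With digits $\xi_j,\eta_j\in\{0,1\}$, define
$$\Gamma_1=\Big\{\sum_{j\ge1}\xi_j8^{-j}\Big\},\qquad\Gamma_2=\Big\{\sum_{j\ge1}\eta_j\vartheta^j\Big\},\qquad h\Big(\sum\eta_j\vartheta^j\Big)=\sum2\eta_j8^{-j}.$$
The map $h$ is $\beta$-Hölder on $\Gamma_2$. Let
$$K=\{(v+h(t),t):v\in\Gamma_1,\ t\in\Gamma_2\}.$$

*The set $K$ has the extension property.* Each $\Gamma_i$ is self-similar and has positive capacity. So $c_\varepsilon(\Gamma_i\cap[x-r,x+r])\ge cr$ for $x\in\Gamma_i$ and $r\le1$. By Lemma 8, both sets satisfy (c).

Given $b$, choose $a'\in(0,b)$, put $b'=\beta a'/2$, and choose $a\in(0,b'/2)$, so that for small $\varepsilon$
$$\omega_{\Gamma_2}(\cdot,\varepsilon^2;a'/2,b/2)\le\tfrac14,\qquad\omega_{\Gamma_1}(\cdot,\varepsilon^2;a,b'/2)\le\tfrac14.$$
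Let $x=(x_1,x_2)\in K$, and let $u$ be admissible for $K$ on $B(x,\varepsilon^a)$.

Suppose that $z_2\in B(x_2,\varepsilon^{a'})$ is within $\varepsilon^2$ of some $t\in\Gamma_2$. Then $u(\cdot,z_2)\le0$ on the $\varepsilon^2$-neighbourhood of $\Gamma_1+h(t)$. This translate contains the point $x'=x_1+h(t)-h(x_2)$, and $|x'-x_1|\le C\varepsilon^{2b'}$. For small $\varepsilon$,
$$B(x',\varepsilon^{2a})\times\{z_2\}\subset B(x,\varepsilon^a),\qquad B(x_1,\varepsilon^b)\subset B(x',\varepsilon^{b'}).$$
Hence $u(z_1,z_2)\le\frac14$ whenever $|z_1-x_1|<\varepsilon^b$. Applying the bound for $\Gamma_2$ to $u(z_1,\cdot)-\frac14$ gives $u\le\frac12$ on $B(x,\varepsilon^b)$. So $K$ satisfies (c).

*The set $K$ can be flattened.* Take two points of $K$ whose digit sequences $(\xi_j+2\eta_j)$ first differ at place $j$. Their first coordinates differ by at least $8^{-j}/2$, and their second coordinates by at most $2\vartheta^j$. So $K$ is the graph of a function $g$ on a compact set, with $|g(v)-g(v')|\le C|v-v'|^{k+1}$.

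Thus $(g,0,\dots,0)$ is a Whitney jet of order $k$, and $g$ extends to $C^k(\mathbb R)$ by [W1]. The diffeomorphism $(x_1,x_2)\mapsto(x_1,x_2-g(x_1))$ maps $K$ into $\mathbb R\times\{0\}$. For the image, the function $1+\log|z_2|/\log(1/\varepsilon)$ is admissible and shows that $\omega\ge1-b$ for every $a$. Hence (c) fails. ∎

**Remark 1 (finite configurations).** In $w_k$ one may replace $c_\varepsilon(D)$ by
$$\max_{y_1,\dots,y_m\in D}\ \prod_{i,j=1}^m\max(|y_i-y_j|,\varepsilon)^{1/m^2},\qquad m=2^k.$$
This quantity is at most $c_\varepsilon(D)$. Sampling the points independently from a maximizing measure shows that it is at least $\varepsilon^{1/m}c_\varepsilon(D)=r_kc_\varepsilon(D)$. So $w_k$ changes by a factor of at most $3$, and the $k$-th term of the test involves only the mutual distances of $2^k$ points of $K$.

**Remark 2 (comparison with a known case).** Consider the symmetric Cantor set whose interval lengths satisfy $\ell_{j+1}=\ell_j^\alpha$. Computing the energy of the uniform measure on a basic interval gives
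$$1/w_k\asymp\sum_{j\ge0}2^{-j}\min(\alpha^j,2^k).$$
Thus $w_k\asymp1$ for $\alpha<2$, $w_k\asymp1/k$ for $\alpha=2$, and $w_k$ decays exponentially for $\alpha>2$. This agrees with the known criterion $\alpha\le2$; see [GP]. For $\alpha=2$ the set is polar, so $c_\varepsilon$ cannot be replaced by ordinary capacity in Theorem 2.

## References

[BP] L. Białas-Cież, R. Pierzchała, *Hölder continuity of Green functions for Markov sets*, arXiv:2611.33131.

[D] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).

[F] L. Frerick, *Extension operators for spaces of infinite differentiable Whitney jets*, J. Reine Angew. Math. 602 (2007).

[FJW1] L. Frerick, E. Jordá, J. Wengenroth, *Tame linear extension operators for smooth Whitney functions*, J. Funct. Anal. 261 (2011).

[FJW2] L. Frerick, E. Jordá, J. Wengenroth, *Whitney extension operators without loss of derivatives*, Rev. Mat. Iberoam. 32 (2016).

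[FJW3] L. Frerick, E. Jordá, J. Wengenroth, *Extension operators for smooth functions on compact subsets of the reals*, arXiv:1611.06808.

[FR] C. Fefferman, F. Ricci, *Some examples of $C^\infty$ extension by linear operators*, Rev. Mat. Iberoam. 28 (2012).

[G] A. Goncharov, *A compact set without Markov's property but with an extension operator for $C^\infty$-functions*, Studia Math. 119 (1996).

[GP] A. Goncharov, Y. Paksoy, *Pawłucki–Pleśniak extension operator for non-Markov sets*, arXiv:2212.04109.

[GU] A. Goncharov, Z. Ural, *Mityagin's extension problem. Progress report*, J. Math. Anal. Appl. 448 (2017).

[M] B. S. Mityagin, *Approximate dimension and bases in nuclear spaces*, Russian Math. Surveys 16 (1961).

[OT] T. Ohsawa, K. Takegoshi, *On the extension of $L^2$ holomorphic functions*, Math. Z. 195 (1987).

[Pl] W. Pleśniak, *Markov's inequality and the existence of an extension operator for $C^\infty$ functions*, J. Approx. Theory 61 (1990).

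[Po] E. A. Poletsky, *Plurisubharmonic functions as solutions of variational problems*, Proc. Sympos. Pure Math. 52, Part 1 (1991).

[PP] W. Pawłucki, W. Pleśniak, *Extension of $C^\infty$ functions from sets with polynomial cusps*, Studia Math. 88 (1988).

[Ra] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[Ry] V. S. Rychkov, *On restrictions and extensions of the Besov and Triebel–Lizorkin spaces with respect to Lipschitz domains*, J. London Math. Soc. 60 (1999).

[S] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.

[Se] R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[St] B. Street, *Function spaces and trace theorems for maximally subelliptic boundary value problems*, arXiv preprint, 2025.

[T] M. Tidten, *Fortsetzungen von $C^\infty$-Funktionen, welche auf einer abgeschlossenen Menge in $\mathbb R^n$ definiert sind*, Manuscripta Math. 27 (1979).

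[V] D. Vogt, *Restriction spaces of $A^\infty$*, Rev. Mat. Iberoam. 30 (2014).

[W1] H. Whitney, *Analytic extensions of differentiable functions defined in closed sets*, Trans. Amer. Math. Soc. 36 (1934).

[W2] H. Whitney, *On ideals of differentiable functions*, Amer. J. Math. 70 (1948).
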